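\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}

\title{A Subgroup Criterion for Babai's Conjecture in Large Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Babai conjectured that every connected Cayley graph of a non-abelian finite simple group $G$ has diameter $(\log|G|)^{O(1)}$. We show that it is enough to reach one suitable subgroup. If the words of length at most $\ell$ include a subgroup with no faithful complex representation of degree at most $10^6(\log_2|G|)^5$, then the diameter is $O(\ell(\log|G|)^5)$. The proof does not use the classification of finite simple groups. As an application, we prove Babai's conjecture, uniformly in the rank and the field, for classical groups of characteristic at least $5$ and generating sets that contain an element $t\neq1$ with $(t-1)^2=0$. This extends the known results on transvections to elements for which $t-1$ has rank up to half the dimension.
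\end{abstract}

\section{Introduction}
\subsection{History and Background}

Let $S$ be a symmetric generating set of a finite group $G$. The \emph{length} $\ell_S(g)$ of an element $g$ is the least number of elements of $S$ whose product is $g$. For $X\subseteq G$, let $\ell_S(X)$ be the largest length of an element of $X$. Then $\diam(G,S)=\ell_S(G)$ is the diameter of the Cayley graph.

\begin{conj}[Babai, \cite{BS92}]
If $G$ is a non-abelian finite simple group, then $\diam(G,S)\leq(\log|G|)^{O(1)}$ for every $S$.
\end{conj}

Helfgott \cite{H08} proved this for $\PSL_2(\F_p)$. Breuillard, Green and Tao \cite{BGT} and Pyber and Szab\'o \cite{PS} extended it to groups of Lie type of bounded rank, with an exponent depending on the rank. Bajpai, Dona and Helfgott \cite{BDH} made that dependence polynomial for untwisted classical groups of large characteristic. For alternating groups, Helfgott and Seress \cite{HS} gave a quasipolynomial bound. For classical groups of dimension $n$ over $\F_q$, Biswas and Yang \cite{BY} obtained the bound $q^{O(n(\log n+\log q)^3)}$, and Halasi, Mar\'oti, Pyber and Qiao \cite{HMPQ} improved it to $q^{O(n(\log n)^2)}$. See \cite{EMST} for a recent account.

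Both of the last two proofs construct a matrix $g$ of small \emph{degree}, meaning that $g-1$ has small rank. The same idea underlies a programme of Pyber, inspired by \cite{BBS} and described in \cite{Eb}. One should find a short element of degree at most $(1-\varepsilon)n$, then a short element of minimal degree, and then use it to reach the whole group. After work of Halasi \cite{Ha} and of Garonzi, Halasi and Somlai \cite{GHS}, the last step was completed for three families of classical groups.

\begin{thm}[Eberhard, \cite{Eb}]
Let $G$ be a special linear, symplectic or special unitary group of dimension $n\geq4$ over $\F_q$. If $S$ contains a transvection, then $\diam(G,S)\leq(n\log q)^{O(1)}$.
\end{thm}

The groups $\Omega_n^\varepsilon(q)$ are left open in \cite{Eb}. Our main result is a sufficient condition of another kind, which does not involve the degrees of matrices.

\begin{thm}[Main Theorem]\label{main}
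Let $G$ be a non-abelian finite simple group. Let $P$ be a subgroup with no faithful complex representation of dimension at most $10^6(\log_2|G|)^5$. Then for every symmetric generating set $S$,
\[
\diam(G,S)=O\big(\ell_S(P)\,(\log|G|)^5\big).
\]
\end{thm}

The subgroup can be very small. If $q$ is fixed and $n$ is large, then $\PSL_n(q)$ has Heisenberg subgroups of order $n^{O(1)}$ that satisfy the hypothesis. The subgroup can also be embedded in any way, so all of its non-trivial elements may have degree proportional to $n$.

We apply the criterion to \emph{quadratic} elements, that is, matrices $t\neq1$ with $(t-1)^2=0$. These include the transvections and the long root elements of orthogonal groups, and their degree can be as large as $n/2$.

\begin{thm}\label{quad}
Let $q$ be a power of a prime $p\geq5$. Let $H$ be $\SL_n(q)$, $\mathrm{Sp}_n(q)$, $\mathrm{SU}_n(\sqrt q)$ or $\Omega^\varepsilon_n(q)$, and suppose that $G=H/Z(H)$ is simple. If a symmetric generating set $S$ of $G$ contains the image of a quadratic element of $H$, then
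\[
\diam(G,S)\leq(\log|G|)^{O(1)},
\]
with an absolute implied constant.
\end{thm}

We do not prove Babai's conjecture itself. Theorem~\ref{main} says nothing about alternating groups, whose subgroups all have small faithful representations. For classical groups it reduces the conjecture to finding one short subgroup, and we do not know how to find one for an arbitrary generating set.

\subsection{Preliminaries}

Implied constants are absolute. We write $\lambda=\log_2|G|$, so a strictly increasing chain of subgroups of $G$ has at most $\lambda$ steps. We assume $1\in S$, so $S^r$ is the set of elements of length at most $r$.

Representations $\pi$ are finite-dimensional and unitary, and we write $gf$ for $\pi(g)f$. For a function $\sigma$ on $G$, put $\pi(\sigma)=\sum_g\sigma(g)\pi(g)$. For a subset $X$, let $u_X$ be the uniform probability measure on $X$. For a subgroup $K$, the operator $E_K=\pi(u_K)$ is the orthogonal projection onto the $K$-invariant vectors. The group $G$ acts on $\ell^2(G)$ by left translation.

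\begin{de}
The \emph{Kazhdan constant} $\kappa(S)$ is the infimum of $\max_{s\in S}\|sf-f\|$ over all unit vectors $f$ in representations of $G$ with no non-zero invariant vector.
\end{de}

The proof of Theorem~\ref{quad} uses the following three known results.

\begin{thm}[\cite{BGT,PS}]\label{bounded}
For each $r$ there is a constant $C_r$ such that $\diam(G,S)\leq(\log|G|)^{C_r}$ for every finite simple group $G$ of Lie type of rank at most $r$ and every $S$.
\end{thm}

\begin{thm}[Dickson, {\cite[Theorem 2.8.4]{Gor}}]\label{dickson}
Let $p\geq5$, and let $\theta\neq0$ be algebraic over $\F_p$. Then $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\\theta&1\end{smallmatrix}\right)$ generate $\SL_2(\F_p(\theta))$.
\end{thm}

\begin{lem}[Schreier]\label{schreier}
If a quotient of a group has diameter at most $\Delta$ with respect to the images of the generators, then the kernel is generated by words of length at most $2\Delta+1$.
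\end{lem}

By Theorem~\ref{bounded} and Lemma~\ref{schreier}, the group $\SL_2(\K)$ has diameter $(\log|\K|)^{O(1)}$ for every finite field $\K$ with at least five elements and every generating set.

\subsection{Outline of the Proof}

\begin{enumerate}
\item A random walk on $G$ has entropy at most $\log|G|$, so at some time its law is almost invariant under the generators. We show that if a measure is almost invariant under $P$, then its Fourier coefficients are much closer to being invariant under a certain subgroup $N\neq1$ of $P$. See Section~\ref{sec:ineq}.
\item We apply this to the worst generating set that contains $P$. If that set were very bad, the conjugates of $N$ would form a still worse one. This proves the Main Theorem. See Section~\ref{sec:worst}.
\item Two quadratic elements generate a quotient of a subgroup of $\SL_2$ over a finite commutative ring. We find short words in such groups in Section~\ref{sec:sl2}.
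\item If $p$ is large, these words give a short copy of $\SL_2(\F_p)$ or $\PSL_2(\F_p)$. If $p$ is small, they reduce the degree to its minimum in one step, and from there we reach a large Heisenberg group. The Main Theorem applies in both cases. See Sections~\ref{sec:reduce} and~\ref{sec:heis}.
\end{enumerate}

The use of entropy increments in the first step comes from Erschler and Karlsson \cite{EK} and from Ozawa's proof of Gromov's theorem \cite{Oz}. Lemma~\ref{gain} combines the idea of Ozawa's inequality with quasirandomness in the sense of Gowers \cite{Gow}. The chain of conjugates in the second step is an argument of Milnor, used for diameters in \cite{EMST}. The relation between quadratic elements and $\SL_2$ is classical \cite{Gor,Th}. In the third step we use congruence filtrations as in \cite{GS,Di}, and balanced commutators as in \cite{BS92}.

\section{An Inequality on Almost Invariant Measures}\label{sec:ineq}

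In this section and the next, $G$ and $P$ are as in Theorem~\ref{main}, and $D=10^6\lambda^4$.

\begin{lem}\label{N}
There is a normal subgroup $N\neq1$ of $P$ such that every irreducible representation of $P$ that is non-trivial on $N$ has dimension greater than $D$.
\end{lem}
\begin{proof}
Let $N$ be the intersection of the kernels of the irreducible representations of $P$ of dimension at most $D$. Suppose that $N=1$. Go through these representations, keeping those that make the common kernel smaller. At most $\lambda$ are kept. Their sum is faithful and has dimension at most $D\lambda$, contrary to the hypothesis on $P$.
\end{proof}

Fix such an $N$. In the next lemma the trivial bound would be of order $\delta$.

\begin{lem}\label{gain}
Let $\psi\in\ell^2(G)$ be a non-negative unit vector. Put $\sigma=\psi^2$ and $\delta=\|\psi-E_P\psi\|$. Then for every representation $\pi$ of $G$ and every unit vector $f$,
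\[
\|(1-E_N)\pi(\sigma)f\|\leq\frac{2\delta}{\sqrt D}+\delta^2.
\]
\end{lem}
\begin{proof}
Let $v$ be a unit vector in $\ker E_N$. We must bound $|\langle\pi(\sigma)f,v\rangle|$.

Let $M$ be the average over $h\in P$ of the orthogonal projections onto the lines spanned by $h^{-1}v$. It is a positive operator of trace $1$ that commutes with $P$. Since $N$ is normal in $P$, its image lies in $\ker E_N$. So each eigenspace with a non-zero eigenvalue has dimension greater than $D$, and $\|M\|\leq1/D$. In other words,
\begin{equation}\label{schur}
\E_{h\in P}|\langle hw,v\rangle|^2\leq1/D\qquad\text{for every unit vector }w.
\end{equation}

Write $\psi=\psi_0+\psi_1$ with $\psi_0=E_P\psi$. Then $\sigma=\psi_0^2+2\psi_0\psi_1+\psi_1^2$. The vector $\pi(\psi_0^2)f$ is $P$-invariant, so it is orthogonal to $v$. The term $\psi_1^2$ contributes at most $\|\psi_1\|^2=\delta^2$. For the middle term, the Cauchy--Schwarz inequality and the identity $\psi_0(hx)=\psi_0(x)$ give
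\[
\Big|\sum_x\psi_0(x)\psi_1(x)\langle xf,v\rangle\Big|^2
\leq\delta^2\sum_x\psi_0(x)^2\,\E_{h\in P}|\langle hxf,v\rangle|^2.
\]
By \eqref{schur}, this is at most $\delta^2/D$.
\end{proof}

\begin{lem}\label{entropy}
Let $T\subseteq G$ be non-empty with $|T|\leq2\lambda$, and let $\mu=\frac12(u_P+u_T)$. For every integer $m\geq1$ there is an integer $0\leq k<m$ such that $\psi=\sqrt{\mu^{*k}}$ satisfies
\[
\|g\psi-\psi\|\leq4\lambda/\sqrt m\qquad\text{for all }g\in P\cup T.
\]
\end{lem}
\begin{proof}
Let $\Ent$ denote Shannon entropy, with natural logarithms. Since $\Ent(\mu^{*m})\leq\lambda$, there is $k<m$ such that $\sigma=\mu^{*k}$ satisfies
\[
\Ent(\mu*\sigma)-\Ent(\sigma)\leq\eta,\qquad\text{where }\eta=\lambda/m.
\]
The left side is the $\mu$-average of the relative entropies of the measures $g\sigma$ with respect to $\mu*\sigma$. The inequality $\log x\leq2(\sqrt x-1)$ shows that the relative entropy of $\alpha$ with respect to $\beta$ is at least $\|\sqrt\alpha-\sqrt\beta\|^2$. Hence, with $\psi'=\sqrt{\mu*\sigma}$,
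\[
\E_{h\in P}\|h\psi-\psi'\|^2+\E_{s\in T}\|s\psi-\psi'\|^2\leq2\eta.
\]
The first average equals $\|\psi-E_P\psi\|^2+\|E_P\psi-\psi'\|^2$. Therefore $\|\psi-\psi'\|\leq2\sqrt\eta$, and $\|h\psi-\psi\|\leq2\sqrt{2\eta}$ for $h\in P$. For $s\in T$ we have $\|s\psi-\psi'\|^2\leq2|T|\eta\leq4\lambda\eta$. In both cases the displacement of $\psi$ is at most $4\sqrt{\lambda\eta}$.
\end{proof}

\section{The Worst Generating Set}\label{sec:worst}

Here we prove the Main Theorem. It is trivial for $P=G$, so we assume $P\neq G$.

\begin{de}
A triple $(\pi,f,T)$ is \emph{admissible} if $\pi$ is a representation of $G$ with no non-zero invariant vector, $f$ is a $P$-invariant unit vector, and $P\cup T$ generates $G$. Its \emph{displacement} is $\max_{s\in T}\|sf-f\|$. Let $\kappa$ be the infimum of the displacements of all admissible triples.
\end{de}

In an admissible triple, the average of $\|gf-f\|^2$ over $G$ is $2$. Every element of $G$ is a product of at most $|G|$ elements of $P\cup T\cup T^{-1}$. So $1/|G|\leq\kappa\leq2$.

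\begin{prop}\label{kappa}
We have $\kappa\geq1/(2\cdot10^4\lambda^4)$.
\end{prop}
\begin{proof}
We may assume $\kappa\leq1/4$. Choose an admissible triple $(\pi,f_0,T)$ of displacement at most $2\kappa$. After discarding redundant elements and adding inverses, $T$ is symmetric and $|T|\leq2\lambda$. Let $\mu=\frac12(u_P+u_T)$.

\emph{Step 1: an eigenvector.} The operator $\pi(\mu)$ is self-adjoint, and $\langle\pi(\mu)f_0,f_0\rangle\geq1-\kappa^2$. So it has a unit eigenvector $f$ with eigenvalue $1-\gamma$, where $0\leq\gamma\leq\kappa^2$. Since
\[
\gamma=\langle(1-\pi(\mu))f,f\rangle\geq\tfrac12\|f-E_Pf\|^2,
\]
we have $\|E_Pf\|\geq1/2$.

Apply Lemma~\ref{entropy} with $m=\lceil1/(4\kappa^2)\rceil$, and let $k$ and $\psi$ be as given there. Then $(1-\gamma)^k\geq3/4$, and every element of $P\cup T$ moves $\psi$ by at most $8\lambda\kappa$.

\emph{Step 2: the conjugates of $N$ hardly move $f$.} Put $r=\lfloor\lambda\rfloor$, and let $x\in(P\cup T)^{r+1}$. For $h\in P$, the element $x^{-1}hx$ is a product of $2r+3\leq5\lambda$ elements of $P\cup T$. Hence
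\[
\|x\psi-E_Px\psi\|\leq40\lambda^2\kappa.
\]
Apply Lemma~\ref{gain} to $x\psi$. Since $\pi((x\psi)^2)f=(1-\gamma)^kxf$ and $\sqrt D=1000\lambda^2$, we get
\begin{equation}\label{eps}
\|(1-E_N)xf\|\leq\varepsilon,\qquad\text{where }\varepsilon=\tfrac43\big(0.08\,\kappa+1600\lambda^4\kappa^2\big).
\end{equation}

\emph{Step 3: a new admissible triple.} Let $T_j$ be the union of the subgroups $y^{-1}Ny$ over $y\in(P\cup T)^j$. The subgroups $\langle T_j\rangle$ are non-trivial and increase with $j$. So $\langle T_j\rangle=\langle T_{j+1}\rangle$ for some $j\leq r$. This subgroup is normalised by $P\cup T$, and $G$ is simple. Hence $T_r$ generates $G$.

Let $z\in N$ and $y\in(P\cup T)^r$. By \eqref{eps}, applied with $x=yh$,
\[
\|y^{-1}zyE_Pf-E_Pf\|\leq\E_{h\in P}\|(z-1)yhf\|\leq2\varepsilon.
\]
So $(\pi,E_Pf/\|E_Pf\|,T_r)$ is admissible, with displacement at most $4\varepsilon$. By the definition of $\kappa$,
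\[
\kappa\leq4\varepsilon\leq\tfrac12\kappa+10^4\lambda^4\kappa^2.
\]
Since $\kappa>0$, the proposition follows.
\end{proof}

\begin{cor}\label{kazhdan}
Every symmetric generating set $S$ satisfies $\kappa(S)^{-1}=O(\ell_S(P)\lambda^4)$.
\end{cor}
\begin{proof}
Put $\ell=\ell_S(P)$. Let $f$ be a unit vector in a representation with no non-zero invariant vector, and let $\delta=\max_{s\in S}\|sf-f\|$. Then $\|f-E_Pf\|\leq\ell\delta$. If $\ell\delta\leq1/2$, then normalising $E_Pf$ gives an admissible triple with $T=S$ and displacement at most $6\ell\delta$. So $\kappa\leq6\ell\delta$. If $\ell\delta>1/2$, the same inequality holds because $\kappa\leq2$.
\end{proof}

The passage from the Kazhdan constant to the diameter is standard, and we include it for completeness.

\begin{lem}\label{todiam}
We have $\diam(G,S)\leq20(\log|G|+2)/\kappa(S)$.
\end{lem}
\begin{proof}
Put $r=20/\kappa(S)\geq10$ and $F(g)=e^{-\ell_S(g)/r}$. Then $\|sF-F\|\leq(2/r)\|F\|$ for $s\in S$. If $\bar F$ is the mean of $F$, viewed as a constant function, it follows that $\|F-\bar F\|\leq\|F\|/10$. Since $\|F\|\geq1$, we get $\bar F\geq0.9\,|G|^{-1/2}$ and $\|F-\bar F\|\leq\|\bar F\|/9$.

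By Chebyshev's inequality, more than half of the elements $g$ satisfy $F(g)\geq\bar F/2$. These have length at most $r(\frac12\log|G|+1)$, and every element of $G$ is a product of two of them.
\end{proof}

Corollary~\ref{kazhdan} and Lemma~\ref{todiam} prove Theorem~\ref{main}. Here are two immediate consequences.

\begin{cor}
Let $G$ be a non-abelian finite simple group. Suppose that some subset of $S$ generates a copy of $\SL_2(q')$ or $\PSL_2(q')$ with $q'>3\cdot10^6\lambda^5$. Then $\diam(G,S)\leq(\log|G|)^{O(1)}$.
\end{cor}
\begin{proof}
This subgroup has length $(\log q')^{O(1)}$, and its non-trivial representations have dimension at least $(q'-1)/2$.
\end{proof}

\begin{cor}
Let $G$ and $P$ be as in Theorem~\ref{main}, with $P$ maximal. Then every non-trivial undirected orbital graph of $G$ on $G/P$ has diameter $O((\log|G|)^5)$.
\end{cor}
\begin{proof}
Such a graph has edges $\{xP,xgP\}$ for some $g\notin P$. Take $S=P\cup\{g,g^{-1}\}$.
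\end{proof}

\section{Short Words in $\SL_2$ over a Finite Ring}\label{sec:sl2}

Fix a prime $p\geq5$ and a polynomial $m\in\F_p[x]$ of degree $d$ that is divisible by $x$. Write
\[
R=\F_p[x]/(m)=R_0\times R_1\times\dots\times R_k,
\]
where the rings $R_i$ are local and $x$ is nilpotent in $R_0$. Then $\SL_2(R)=\prod_i\SL_2(R_i)$. In this section a \emph{word} is a word in
\[
A=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad B=\begin{pmatrix}1&0\\x&1\end{pmatrix}
\]
and their inverses. Our goal is the following.

\begin{prop}\label{sl2}
\begin{enumerate}
\item For $i\geq1$, every element of the direct factor $\SL_2(R_i)$ is a word of length $(d\log p)^{O(1)}$.
\item The matrix $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)\in\SL_2(R)$ is a word of length $p\,(d\log p)^{O(1)}$.
\end{enumerate}
\end{prop}

For $i\geq1$ we have $R_i\cong\K_i[y]/(y^{e_i})$. Here $\K_i=\F_p(\theta_i)$, the element $\theta_i\neq0$ is a root of $m$, and $x$ corresponds to $\theta_i+y$. Different $\theta_i$ have different minimal polynomials. Let $\Delta=(d\log p)^{O(1)}$ bound the diameters of all the groups $\SL_2(\K_i)$, for all generating sets.

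We shall use the following identity, which holds for any matrices $\zeta,\omega$ and any scalar $a$:
\begin{equation}\label{square}
(1+a\omega)\zeta(1-a\omega)+(1-a\omega)\zeta(1+a\omega)-2\zeta=-2a^2\omega\zeta\omega.
\end{equation}
If $\omega^2=0$, the first two terms are conjugates of $\zeta$.

\begin{lem}\label{adjoint}
Let $\K$ be a finite field of odd characteristic, and let $0\neq\zeta\in\mathfrak{sl}_2(\K)$. Then every element of $\mathfrak{sl}_2(\K)$ is a sum of at most $24$ conjugates of $\pm\zeta$ under $\SL_2(\K)$.
\end{lem}
\begin{proof}
Nilpotent matrices span $\mathfrak{sl}_2(\K)$, and the trace form is non-degenerate. So some nilpotent $\omega$ has $\omega\zeta\omega=\tr(\omega\zeta)\omega\neq0$. Every element of $\K$ is a difference of two squares. By \eqref{square}, every element of the line $\K\omega$ is a sum of eight conjugates of $\pm\zeta$. Three conjugates of this line span $\mathfrak{sl}_2(\K)$.
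\end{proof}

For the next two lemmas fix $i\geq1$, and write $\K,\theta,e$ for $\K_i,\theta_i,e_i$. Let $\Gamma=\SL_2(R_i)$, and let $\Gamma_j$ be the kernel of reduction modulo $y^j$. For $1\leq j<e$, the \emph{layer} $\Gamma_j/\Gamma_{j+1}$ is the adjoint module $\mathfrak{sl}_2(\K)$. Commutators induce the Lie bracket between layers.

\begin{lem}\label{project}
Every element of $\Gamma$ is the $i$-th component of a word of length $(d\log p)^{O(1)}$.
\end{lem}
\begin{proof}
By Theorem~\ref{dickson}, the words of length at most $\Delta$ cover $\Gamma/\Gamma_1=\SL_2(\K)$. So we may assume $e\geq2$.

Choose $a\in\{1,2\}$ with $2+a\theta\neq\pm2$. The matrix $A^aB$ has trace $2+a\theta+ay$, so its order $o$ modulo $y$ is prime to $p$. If $(A^aB)^o$ were trivial modulo $y^2$, its two eigenvalues in $\overline{\K}[y]/(y^2)$ would be $o$-th roots of unity. These are constants, whereas the trace is not constant. So some word has a non-zero class in the first layer. By Lemma~\ref{schreier}, there is such a word of length at most $2\Delta+1$.

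Let $\ell_j$ be the length needed to represent every class in the $j$-th layer. Lemma~\ref{adjoint} gives $\ell_1=O(\Delta)$. For $2\leq j<e$, a suitable commutator from the layers $\lfloor j/2\rfloor$ and $\lceil j/2\rceil$ has a non-zero class in the $j$-th layer. So Lemma~\ref{adjoint} gives
\[
\ell_j\leq48\big(\ell_{\lfloor j/2\rfloor}+\ell_{\lceil j/2\rceil}+\Delta\big).
\]
Hence $\ell_j=O(\Delta j^{O(1)})$. Correcting one layer at a time, we reach any element of $\Gamma$ with length at most $\Delta+\sum_{j<e}\ell_j$.
\end{proof}

\begin{lem}\label{isolate}
There is a word $w$ of length $(d\log p)^{O(1)}$ that is non-trivial in $\PSL_2(\K)$ and whose components other than the $i$-th are all trivial.
\end{lem}
\begin{proof}
Let $j\geq1$ with $j\neq i$. An isomorphism $\PSL_2(\K_j)\to\PSL_2(\K)$ is a field isomorphism followed by a conjugation. Since $\tr(AB)^2-\tr(AB^{-1})^2=8x$, an isomorphism that respects the images of $A$ and $B$ would carry $\theta_j$ to $\theta$. This is impossible. Both groups are simple, so some word is trivial in $\PSL_2(\K_j)$ and non-trivial in $\PSL_2(\K)$. By Lemma~\ref{schreier}, there is such a word $w_j$ of length at most $2\Delta+1$.

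If two words $u,v$ are non-trivial in $\PSL_2(\K)$, then so is $[u,gvg^{-1}]$ for some word $g$ of length at most $\Delta$. This commutator lies in every normal subgroup that contains $u$ or $v$. Combine $A$ and the words $w_j$ by this operation along a balanced binary tree. After $O(\log d)$ levels we have a word that is non-trivial in $\PSL_2(\K)$ and trivial in every other $\PSL_2(\K_j)$.

For $j\geq1$, the kernel of $\SL_2(R_j)\to\PSL_2(\K_j)$ is soluble of derived length $O(\log(2d))$. The same is true of the image of $\langle A,B\rangle$ in $\SL_2(R_0)$, which is unitriangular modulo $x$. So $O(\log(2d))$ further operations with $u=v$ make every component other than the $i$-th trivial. Each level changes the largest length from $\ell$ to at most $4(\ell+\Delta)$, which gives the stated bound.
\end{proof}

\begin{lem}\label{iwahori}
Every element of $\SL_2(R_0)$ that is upper unitriangular modulo $x$ is the $0$-th component of a word of length $O(p\,d^{O(1)})$.
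\end{lem}
\begin{proof}
Let $E_{ab}$ denote the matrix units. Give $x^jE_{12}$ weight $2j+1$, give $x^jE_{11}$ and $x^jE_{22}$ weight $2j$, and give $x^jE_{21}$ weight $2j-1$. Weights add under multiplication. For $s\geq1$, let $I_s$ consist of the matrices in $\SL_2(R_0)$ that differ from $1$ by terms of weight at least $s$. Then $I_1$ is the group in the statement, and $I_{2d}=1$.

The quotient $I_s/I_{s+1}$ is spanned by $x^j(E_{11}-E_{22})$ if $s=2j$, and by $x^jE_{12}$ and $x^{j+1}E_{21}$ if $s=2j+1$. Commutators induce the Lie bracket. The two spanning elements of weight $1$ are represented by $A$ and $B$.

Since $p$ is odd, each spanning element of weight $s\geq2$ is a non-zero multiple of a bracket of two spanning elements, of weights $s_1,s_2\geq1$ with $s_1+s_2=s$ and $|s_1-s_2|\leq2$. In particular $s_1,s_2\leq3s/4$. By induction, a non-zero multiple of each spanning element of weight $s$ is represented by a word of length at most $s^5$. Correcting one quotient at a time, we write any element of $I_1$ as a product of at most $4d$ powers of these words, with exponents less than $p$.
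\end{proof}

\begin{proof}[Proof of Proposition~\ref{sl2}]
Fix $i\geq1$, and let $w\in\Gamma$ be given by Lemma~\ref{isolate}. The conjugates of $w$ generate $\SL_2(\K)$ modulo $y$, so products of at most $\Delta$ conjugates of $w^{\pm1}$ cover $\Gamma/\Gamma_1$. The element $w$ acts non-trivially on each layer. Hence each layer contains a non-zero class $[w,\gamma]$, and by Lemma~\ref{adjoint} it is covered by products of $48$ conjugates of $w^{\pm1}$.

Thus every element of $\Gamma$ is a product of at most $\Delta+48d$ conjugates of $w^{\pm1}$ by elements of $\Gamma$. Since the other components of $w$ are trivial, each conjugator may be replaced by any word with the same $i$-th component. Lemma~\ref{project} now gives the first statement.

For the second statement, use Lemma~\ref{iwahori} to obtain the right $0$-th component. Then correct the remaining components by the first statement.
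\end{proof}

\section{Quadratic Elements and Degree Reduction}\label{sec:reduce}

In this section and the next, $H$ and $G$ are as in Theorem~\ref{quad}, and $V=\F_q^n$ is the natural module. By Theorem~\ref{bounded}, we may assume that $n$ exceeds any given constant. Note that $\lambda\leq n^2\log_2q=O(\lambda)$.

Lift $S$ to a symmetric subset of $H$ that contains $1$ and the quadratic element $t=1+\nu$, and keep the name $S$. This set generates $H$, because $H$ is perfect. We call an element or a subset of $H$ \emph{short} if its length is $\lambda^{O(1)}$. The implied constant will be increased only a bounded number of times.

We begin with a standard escape argument.

\begin{lem}\label{escape}
Let $\phi$ be a map from $H$ to an $\F_p$-vector space, given by polynomials of degree at most $4$ in the $\F_p$-coordinates of $g$ and $g^{-1}$. Then $\phi(S^r)$ and $\phi(H)$ have the same $\F_p$-span, where $r=(2n^2\log_pq+1)^4$.
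\end{lem}
\begin{proof}
The $\F_p$-valued functions of this kind form a space of dimension at most $r$ that is invariant under left translation. Let $Z_j$ be the subspace of those that vanish on $S^j$. Then $Z_j=Z_{j+1}$ for some $j\leq r$, so $Z_j$ is invariant under $S$ and hence under $H$. Its elements vanish at $1$, so $Z_j=0$. Apply this to the compositions of $\phi$ with linear functionals.
\end{proof}

Let $\F_0=\F_{\sqrt q}$ in the unitary case, and $\F_0=\F_q$ otherwise. Let $\g$ be the $\F_0$-space of traceless matrices in the linear case, and of matrices that are skew-adjoint for the invariant form $(\ ,\ )$ otherwise. If $\xi^2=0$, then $1+\xi\in H$ if and only if $\xi\in\g$.

When there is a form, each $w\in\g$ defines a form $(wu,v)$ on $V$. It is symmetric in the symplectic case, skew-Hermitian in the unitary case, and alternating in the orthogonal case. In particular, elements of $\g$ have even rank in the orthogonal case.

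\begin{de}
Let $r_0=2$ in the orthogonal case, and $r_0=1$ otherwise. A \emph{root element} is an element $\omega\in\g$ of rank $r_0$ with $\omega^2=0$.
\end{de}

\begin{lem}\label{roots}
\begin{enumerate}
\item Let $\omega$ be a root element. The elements of $\g$ with image in $\im\omega$ and kernel containing $\ker\omega$ form the line $\F_0\omega$. For $w\in\g$ we have $\tr(\omega w)\in\F_0$ and $\omega w\omega=r_0^{-1}\tr(\omega w)\,\omega$.
\item Let $0\neq\zeta\in\g$ with $\zeta^2=0$. There is a root element $\omega$ such that $\tr(\zeta\omega)\neq0$ and $\F_0\omega$ lies in the $\F_p$-span of the $H$-conjugates of $\zeta$.
\end{enumerate}
\end{lem}
\begin{proof}
The first assertion of (1) is clear in the linear case. In the other cases, the elements in question correspond to symmetric or skew-Hermitian forms on a line, or to alternating forms on a plane. Each of these spaces is one-dimensional over $\F_0$. Now $\omega w\omega$ is such an element, say $\omega w\omega=\theta\omega$. The map $\omega w$ has image in $\im\omega$ and acts there as the scalar $\theta$, so $\tr(\omega w)=r_0\theta$.

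For (2), we first find $\omega$ with $\tr(\zeta\omega)\neq0$. In the linear case, choose a vector $v$ with $\zeta v\neq0$ and a functional $\phi$ with $\phi(v)=0$ and $\phi(\zeta v)\neq0$. Take $\omega=\phi(\cdot)v$.

In the other cases, $\im\zeta$ is totally isotropic and $\ker\zeta=(\im\zeta)^\perp$. So $\ker\zeta$ has a totally isotropic complement $Y$, on which the form $(\zeta u,v)$ is non-degenerate. In the symplectic and unitary cases, choose $v\in Y$ with $(\zeta v,v)\neq0$, and let $\omega$ be a non-zero multiple of $(\cdot,v)v$ that lies in $\g$. In the orthogonal case, choose $u,v\in Y$ with $(\zeta u,v)\neq0$, and take $\omega=(\cdot,v)u-(\cdot,u)v$.

By (1), $\omega\zeta\omega$ is a non-zero $\F_0$-multiple of $\omega$. Every element of $\F_0$ is a difference of two squares, so \eqref{square} finishes the proof.
\end{proof}

\begin{lem}\label{pair}
Let $\nu'$ be an $H$-conjugate of $\nu$, and let $t'=1+\nu'$.
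\begin{enumerate}
\item The matrix $1+\nu\nu'\nu$ is a word of length $p\lambda^{O(1)}$ in $t$ and $t'$.
\item If $\tr(\nu\nu')\neq0$, then the words of length $\lambda^{O(1)}$ in $t$ and $t'$ include a non-central subgroup of $H$ that is a quotient of $\SL_2(\F_p)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathcal A=\F_p\langle\alpha,\beta\rangle/(\alpha^2,\beta^2)$. It has a basis of alternating words in $\alpha$ and $\beta$. The assignment $\alpha\mapsto E_{12}$, $\beta\mapsto xE_{21}$ sends these words to linearly independent matrices, so it embeds $\mathcal A$ in $M_2(\F_p[x])$. The image contains $xM_2(\F_p[x])$, and $\alpha\beta+\beta\alpha$ is sent to the scalar $x$.

Let $\rho:\mathcal A\to\End(V)$ send $\alpha$ to $\nu$ and $\beta$ to $\nu'$. Then $\rho(x)=c$, where $c=\nu\nu'+\nu'\nu$. Let $m_0$ be the minimal polynomial of $c$ over $\F_p$, and put $m=xm_0$. Its degree is at most $n\log_pq+1$. Since $mM_2(\F_p[x])\subseteq m_0\mathcal A$, the map $\rho$ factors through the image of $\mathcal A$ in $M_2(R)$, where $R=\F_p[x]/(m)$.

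We therefore get a homomorphism $\langle A,B\rangle\to H$ with $A\mapsto t$ and $B\mapsto t'$. It sends $1+xE_{12}$ to $1+\nu\nu'\nu$. So (1) follows from Proposition~\ref{sl2}.

If $\tr(\nu\nu')\neq0$, then $c$ is not nilpotent. So $R$ has a factor $R_1$ in which $x$ is a unit, and its idempotent $\epsilon$ satisfies $\epsilon(c)\neq0$. By Proposition~\ref{sl2}, the subgroup $\SL_2(\F_p)$ of $\SL_2(R_1)$ consists of words of length $\lambda^{O(1)}$. Its image in $H$ contains $1+\epsilon(c)\nu$. The subspace $\im\epsilon(c)$ is invariant under $\nu$ and $\nu'$, and $c$ is invertible on it. Hence $\epsilon(c)\nu\neq0$. So the image contains a non-trivial unipotent element, which is not central.
\end{proof}

\begin{prop}\label{reduce}
Suppose that $p\leq3\cdot10^6\lambda^5$. Then there is a root element $\xi$ such that the subgroup $1+\F_0\xi$ is short.
\end{prop}
\begin{proof}
Let $W$ be the $\F_p$-span of the $H$-conjugates of $\nu$. By Lemma~\ref{escape}, the space $\nu W\nu$ has an $\F_p$-basis of matrices $\nu(g\nu g^{-1})\nu$ with $g$ short. By Lemma~\ref{pair}, the corresponding elements of $1+\nu W\nu$ are short. This is an elementary abelian $p$-group of rank at most $n^2\log_pq$, so all of it is short.

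By Lemma~\ref{roots}, there is a root element $\omega$ with $\F_0\omega\subseteq W$ and $\tr(\nu\omega)\neq0$. Put $\xi=\nu\omega\nu$. Then $\xi\neq0$, since otherwise $\nu\omega$ would be nilpotent. Also $\xi$ lies in $\g$, has square zero, and has rank at most $r_0$. So $\xi$ is a root element, and $\F_0\xi\subseteq\nu W\nu$.
\end{proof}

\section{From a Root Subgroup to a Heisenberg Group}\label{sec:heis}

Let $\xi$ be a root element, and put $U=1+\F_0\xi$ and $X=\im\xi$. Let $Q$ be the subgroup of $H$ that acts trivially on each of $X$, $(\ker\xi)/X$ and $V/\ker\xi$.

This is the familiar Heisenberg group with centre $U$. The quotient $Q/U$ is an $\F_0$-space of dimension at most $2n$ and size at least $q^{n-4}$. The commutator map is a non-degenerate alternating $\F_0$-bilinear form on $Q/U$ with values in $U$. Consequently, an irreducible representation of $Q$ that is non-trivial on $U$ has dimension $|Q/U|^{1/2}$.

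\begin{prop}\label{heis}
If $U$ is short, then $Q$ is short.
\end{prop}
\begin{proof}
For an $H$-conjugate $\eta$ of $\xi$, put $\theta(\eta)=r_0^{-1}\tr(\xi\eta)\in\F_0$. Call $\eta$ \emph{opposite} if $\theta(\eta)\neq0$.

\emph{Step 1: diagonal elements.} Suppose that $\eta$ is opposite, and put $\hat\eta=\eta/\theta(\eta)$. By Lemma~\ref{roots}, $\xi\hat\eta\xi=\xi$ and $\hat\eta\xi\hat\eta=\hat\eta$. So $\xi$, $\hat\eta$, $\xi\hat\eta$ and $\hat\eta\xi$ multiply like the matrix units $E_{12}$, $E_{21}$, $E_{11}$ and $E_{22}$, and
\begin{equation}\label{split}
V=X\oplus(\ker\xi\cap\ker\eta)\oplus\im\eta.
\end{equation}
For $a\in\F_0^\times$, let
\[
h_\eta(a)=1+(a-1)\xi\hat\eta+(a^{-1}-1)\hat\eta\xi.
\]
It acts on the three summands as $a$, $1$ and $a^{-1}$. As in $\SL_2(\F_0)$, it is a product of four elements of $U\cup(1+\F_0\eta)$. So it is short whenever $\eta=g\xi g^{-1}$ with $g$ short.

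By Lemma~\ref{roots}, some conjugate of $\xi$ is opposite. By Lemma~\ref{escape}, there is an opposite conjugate $\eta_0$ with a short conjugator. Write $h_0$ for $h_{\eta_0}$.

\emph{Step 2: short elements of $Q$.} Write endomorphisms of $V$ as $3\times3$ block matrices, using \eqref{split} for $\eta_0$. For any matrix $w$, let $\overline w$ be its part in the blocks $(1,2)$ and $(2,3)$. The group $Q$ consists of the block upper unitriangular elements of $H$. The map $u\mapsto\overline u$ is a homomorphism from $Q$ onto an additive group $\overline Q$, with kernel $U$. Conjugation by $h_0(a)$ multiplies $\overline u$ by $a$.

For opposite $\eta$, put $v_\eta=h_\eta(-1)h_0(-1)$. Both factors act as $-1$, $1$ and $-1$ on $X$, $(\ker\xi)/X$ and $V/\ker\xi$. So $v_\eta\in Q$. The formula for $h_\eta(-1)$ gives
\[
\overline{v_\eta}=\frac{\Lambda(\eta)}{\theta(\eta)},\qquad\text{where }\Lambda(\eta)=\overline{-2(\xi\eta+\eta\xi)h_0(-1)}.
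\]

\emph{Step 3: these elements span.} Let $r$ be as in Lemma~\ref{escape}. Let $\overline Q_0$ be the $\F_0$-span of the elements $\overline{v_\eta}$, where $\eta=g\xi g^{-1}$ is opposite and $g\in S^r$. The map
\[
g\mapsto\theta(g\xi g^{-1})\,\Lambda(g\xi g^{-1})
\]
is polynomial of degree at most $4$, and it sends $S^r$ into $\overline Q_0$. By Lemma~\ref{escape}, it sends all of $H$ into $\overline Q_0$. Thus $\overline{v_\eta}\in\overline Q_0$ for every opposite $\eta$.

Now let $u\in Q$. It commutes with $\xi$, so $\eta=u\eta_0u^{-1}$ is opposite and $h_\eta=uh_0u^{-1}$. Then $v_\eta=u\,h_0(-1)u^{-1}h_0(-1)$, which gives $\overline{v_\eta}=2\overline u$. Hence $\overline Q_0=\overline Q$.

It follows that every element of $Q$ is a product of one element of $U$ and at most $2n$ elements $h_0(a)v_\eta h_0(a)^{-1}$ with $v_\eta$ short.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quad}]
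Suppose first that $p>3\cdot10^6\lambda^5$. By Lemmas~\ref{roots} and~\ref{escape}, there is a short $g$ with $\tr(\nu g\nu g^{-1})\neq0$. By Lemma~\ref{pair}, $G$ has a short subgroup $P$ that is a non-trivial quotient of $\SL_2(\F_p)$. Its non-trivial representations have dimension at least $(p-1)/2>10^6\lambda^5$.

Suppose now that $p\leq3\cdot10^6\lambda^5$. By Propositions~\ref{reduce} and~\ref{heis}, $H$ has a short subgroup $Q$ as above. It is a $p$-group, so it is isomorphic to its image $P$ in $G$. Every faithful representation of $P$ has dimension at least $q^{(n-4)/2}$. Since $\lambda\leq n^2\log_2q$, this exceeds $10^6\lambda^5$ once $n$ is larger than an absolute constant.

In both cases Theorem~\ref{main} gives $\diam(G,S)\leq\lambda^{O(1)}$.
\end{proof}

\section{Consequences for the Spectral Gap and Mixing Time}

The \emph{spectral gap} of $S$ is $1$ minus the largest eigenvalue of $\pi(u_S)$ on the functions of mean zero on $G$. The \emph{mixing time} is the least $k$ for which the $k$-th convolution power of $\frac12(u_{\{1\}}+u_S)$ is within $1/(2|G|)$ of the uniform measure at every point.

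\begin{cor}
Let $G$, $P$ and $S$ be as in Theorem~\ref{main}, and put $\ell=\ell_S(P)$. Then the reciprocal of the spectral gap is $O(|S|\ell^2(\log|G|)^8)$, and the mixing time is $O(|S|\ell^2(\log|G|)^9)$. In the setting of Theorem~\ref{quad}, both quantities are at most $|S|(\log|G|)^{O(1)}$.
\end{cor}
\begin{proof}
Let $\gamma$ be the spectral gap, and let $f$ be a corresponding unit eigenvector. Then
\[
\gamma=\frac1{2|S|}\sum_{s\in S}\|sf-f\|^2\geq\frac{\kappa(S)^2}{2|S|}.
\]
After $k$ steps, the distance to the uniform measure at any point is at most $(1-\gamma/2)^k$. So the mixing time is $O(\gamma^{-1}\log|G|)$. The first statement now follows from Corollary~\ref{kazhdan} if $P\neq G$. The case $P=G$ and the second statement follow from the inequality $\kappa(S)\geq1/\diam(G,S)$.
\end{proof}

\end{document}
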